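# Torsion in random simplicial complexes away from the phase transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the torsion in the homology of the Linial–Meshulam complex $Y_d(n,p)$, for every $d\ge2$, whenever $np$ is bounded away from the critical constant $c_d$. Below $c_d$ there is no torsion. This proves the conjecture of Linial and Peled that the threshold for top homology does not depend on the coefficients. Above $c_d$ the torsion has bounded exponent, and almost all of it comes from Möbius strips, which we count. This settles the torsion conjecture of Łuczak and Peled: it holds below $c_d$, and above $c_d$ it holds exactly when $n^{d-2}(np)^5e^{-5np}\to0$. The proof above $c_d$ uses the unique-neighbour approach to local testability of Kaufman and Oppenheim.

## 1. Introduction

Fix $d\ge2$. The complex $Y=Y_d(n,p)$ has vertex set $[n]$ and a full $(d-1)$-skeleton, and it contains each $d$-face independently with probability $p$. "Whp" means with probability tending to 1.

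Let $t_*$ be the unique root in $(0,1)$ of $(d+1)(1-t)+(1+dt)\log t=0$, and put $c_d=-\log t_*/(1-t_*)^d$. Thus $c_2\approx2.754$ and $c_3\approx3.907$. For $c>c_d$, let $t=t(c)$ be the smallest positive root of $t=e^{-c(1-t)^d}$, and put $a=a(c)=1-t$.

### Previous results

Aronshtam and Linial [1] and Linial and Peled [9] proved that $c_d/n$ is the threshold for real $d$-cycles other than boundaries of $(d+1)$-simplices. The paper [9] also computes the real Betti numbers. Its method is spectral and does not apply in positive characteristic. Two conjectures followed.

**Conjecture (Linial–Peled [9]).** The threshold is $c_d/n$ for every coefficient ring.

**Conjecture (Łuczak–Peled [10]).** If $|np-c_d|$ is bounded away from 0, then $H_{d-1}(Y;\mathbb Z)$ is torsion-free whp.

Near $c_d$, experiments show a burst of enormous torsion [7]. Mészáros [12] records as open, already for $d=2$, both the second conjecture and the weaker statement that the mod $\ell$ and real Betti numbers agree to leading order.

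To my knowledge, torsion was previously understood only in two ranges.

- Below the collapsibility threshold, the results of Aronshtam, Linial, Łuczak and Meshulam [2] apply to all coefficients. This threshold is $np\approx2.455$ for $d=2$. For large $d$ it is about $\log d$, whereas $c_d\approx d+1$.
- The group $H_{d-1}(Y;\mathbb Z)$ vanishes at $np\sim d\log n$. After Hoffman, Kahle and Paquette [6], this was proved by Łuczak and Peled [10] for $d=2$ and by Newman and Paquette [14] in general. For $d=2$, torsion-freeness just below this threshold is also proved in [10].

### New results

**Theorem A.**

1. If $np$ is bounded, then for each $j$,
$$\mathbb E\max_{\mathbb K}|\beta_j(Y;\mathbb K)-\beta_j(Y;\mathbb Q)|=O(n^d/\log n),$$
where the maximum is over all fields.
2. If $np\le c_d-\varepsilon$ for a fixed $\varepsilon>0$, then whp $H_{d-1}(Y;\mathbb Z)$ is torsion-free, and for every coefficient ring $H_d(Y)$ is generated by boundaries of $(d+1)$-simplices.

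Above $c_d$, the integral cycles found in [1] survive over every ring. So Theorem A proves the Linial–Peled conjecture.

For $c=np>c_d$ define
$$\mu=\frac{n^{d-2}}{(d-2)!}\sum_{k\ge5}\frac{2^k-2k(k-2)}{4k}\,\bigl(c\,t\,a^{d-1}\bigr)^k .$$
Write the torsion subgroup of $H_{d-1}(Y;\mathbb Z)$ as $(\mathbb Z/2)^X\oplus G$, where $G$ has no direct summand $\mathbb Z/2$.

**Theorem B.** Let $np\ge c_d+\varepsilon$ for a fixed $\varepsilon>0$.

1. Whp the torsion subgroup is a direct sum of groups of order at most $2^{d(2d+1)}$.
2. If $\mu\to\mu_0<\infty$, then $G=0$ whp, and $X$ converges in law to $\mathrm{Poisson}(\mu_0)$.
3. If $\mu\to\infty$, then $X/\mu\to1$ and $(\log|G|)/\mu\to0$ in probability.

Lemma 1 below shows that $\mu=\Theta(n^{d-2}(np)^5e^{-5np})$ in this range. This gives the following.

**Corollary C.** The Łuczak–Peled conjecture holds below $c_d$. It fails at $p=c/n$ for every constant $c>c_d$ and every $d\ge2$. For $np\ge c_d+\varepsilon$, the group $H_{d-1}(Y;\mathbb Z)$ is torsion-free whp if and only if
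$$np\to\infty\quad(d=2),\qquad\qquad np-\tfrac{d-2}{5}\log n-\log\log n\to+\infty\quad(d\ge3).$$

For $d=2$ and $c$ just above $c_2$, the limiting probability of torsion is only about $10^{-3}$, so it is easy to miss in experiments.

### Method

Kaufman and Oppenheim [8] prove local testability for codes whose constraints satisfy many short linear dependencies. Their key idea is that a dependency cannot contain exactly one violated constraint, while a small, locally small, nonempty set of constraints must have such a *unique neighbour*. This argument sees only supports, so it can treat all primes at once.

Here the variables are the $(d-1)$-faces, the constraints are the $d$-faces, and the dependencies are the $(d+2)$-sets of vertices. Sections 3 and 4 supply the estimates needed for local smallness. Section 5 applies the unique-neighbour argument to eliminate most variables. For $d=2$, a version of that step also appears in [10]. Sections 6 and 7 analyse the variables that remain.

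The obstruction that survives is a Möbius strip whose boundary is null-homologous in the rest of the complex. Mészáros [11] used the five-vertex Möbius strip to produce 2-torsion in determinantal hypertrees; see also [13].

### Quoted results

Besides standard probabilistic inequalities, we use the following.

- **(Q1)** [9]. For $c<c_d$, whp $H_d(Y_d(n,c/n);\mathbb Q)$ is spanned by boundaries of $(d+1)$-simplices. For $c>c_d$, whp a fraction $a^{d+1}+o(1)$ of all $(d+1)$-sets $\sigma$ have $\partial\sigma$ rationally null-homologous in $Y_d(n,c/n)$.
- **(Q2)** [2]. A *core* is a nonempty set of $d$-faces in which no $(d-1)$-face has degree one. For every $c$ there is $\delta>0$ such that whp every core in $Y_d(n,c/n)$ with at most $\delta n^d$ faces contains the boundary of a $(d+1)$-simplex.
- **(Q3)** [14]. If $np\ge2d\log n$, then $H_{d-1}(Y;\mathbb Z)=0$ whp.
- **(Q4)** [3]. A $\{0,\pm1\}$-matrix that is not totally unimodular has a submatrix with all row and column sums even and total sum not divisible by 4.

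## 2. Preliminaries

A *ridge* is a $d$-subset of $[n]$, and a *simplex* is a $(d+1)$-subset. Let $E$ and $T$ be the sets of ridges and simplices, and let $N=|E|$. We identify $Y$ with a subset of $T$. "With overwhelming probability" (wop) means with probability $1-\exp(-n^{\Omega(1)})$. The letter $\ell$ denotes a prime, and $\mathbb Z_{(\ell)}$ is the localization of $\mathbb Z$ at $\ell$.

Put
$$M(Y)=\mathbb Z^E/\langle\partial\sigma:\sigma\in Y\rangle .$$
A *cocycle* of $Y$ is a homomorphism from $M(Y)$ to an abelian group, viewed as a function on ridges.

The boundary map sends $M(Y)$ onto the free abelian group $\mathcal Z$ of reduced $(d-2)$-cycles, with kernel $H_{d-1}(Y;\mathbb Z)$. So $M(Y)$ and $H_{d-1}(Y;\mathbb Z)$ have the same torsion subgroup, denoted $\operatorname{Tor}Y$. Put $b_\ell(Y)=\dim(\operatorname{Tor}Y\otimes\mathbb F_\ell)$ and $b(Y)=\sum_\ell b_\ell(Y)$. Smith normal form and Hadamard's inequality give
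$$b_\ell=\operatorname{rank}_{\mathbb Q}\partial-\operatorname{rank}_{\mathbb F_\ell}\partial,\qquad \sum_\ell b_\ell\log\ell\le\log|\operatorname{Tor}Y|\le\tfrac N2\log(d+1).\tag{1}$$
In particular, only $O(n^d)$ primes divide $|\operatorname{Tor}Y|$.

The *shadows* $\mathrm{Sh}_{\mathbb Z}(Y)\subseteq\mathrm{Sh}_\ell(Y)\subseteq\mathrm{Sh}_{\mathbb Q}(Y)$ consist of those $\sigma\in T$ for which the order of $\partial\sigma$ in $M(Y)$ is, respectively, 1, finite and prime to $\ell$, and finite. They increase with $Y$. Also $\mathrm{Sh}_\ell(Y)=\mathrm{Sh}_{\mathbb Q}(Y)$ unless $\ell$ divides $|\operatorname{Tor}Y|$. Since $\partial\partial=0$, we have:

**(UN)** No $(d+2)$-set contains exactly one simplex outside $\mathrm{Sh}_\ell(Y)$.

**Lemma 1.** For $c>c_d$, the function $t(c)$ is continuous, $a^d>1/2$, and $dct<1$. As $c\to\infty$, $t\sim e^{-c}$.

*Proof.* The function defining $t_*$ tends to $-\infty$ at 0. At $e^{-d}$ it equals $1-(d^2+d+1)e^{-d}>0$. So $t_*<e^{-d}$. For $c>c_d$ we have $e^{-c(1-t_*)^d}<t_*$, so $t<t_*$.

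Thus $\lambda=-\log t>d$, and $c=\lambda/(1-e^{-\lambda})^d$. This expression is strictly increasing for $\lambda\ge d$, which gives continuity. Next, $a^d\ge1-de^{-d}>1/2$, and
$$dct=d\lambda e^{-\lambda}/a^d\le d^2/(e^d-d)<1.$$
Finally $t\le e^{-c/2}$, so $c(1-a^d)\le dct\to0$ as $c\to\infty$. ∎

**Lemma 2.** (a) Let $R$ be $\mathbb Q$ or $\mathbb Z_{(\ell)}$. Every family in a $k$-generated $R$-module has a subfamily of size at most $k$ with the same span.

(b) Every family in $\operatorname{Tor}Y$ has a subfamily of size at most $b(Y)$ generating the same subgroup.

*Proof.* (a) The span is $k$-generated, since $R$ is a principal ideal domain. Apply Nakayama's lemma.

(b) Let $H$ be the subgroup generated. For each $\ell$, choose at most $b_\ell(Y)$ members spanning $H/\ell H$. Together these generate $H$. ∎

## 3. Proof of Theorem A

We adapt the pinning idea used for sparse random matrices in [4], and combine it with Lindeberg replacement.

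Let $\Lambda\le\mathbb K^E$ be a subspace, and identify ridges with basis vectors. A ridge is *frozen* if it lies in $\Lambda$. A simplex $\sigma$ is *defective* if some vector of $\Lambda$ has support exactly the ridges of $\sigma$, but these ridges are not all frozen. If $\sigma$ is not defective, then whether a vector with this support lies in $\Lambda$ does not depend on its coefficients.

**Lemma 3.** Let $\zeta=n^{-1/(2d+1)}$. There is a random set $P\subseteq E$ with $\mathbb E|P|=O(\zeta N)$ such that, for every $\mathbb K$ and $\Lambda$, the expected fraction of simplices defective for $\Lambda+\operatorname{span}P$ is $O(\zeta)$.

*Proof.* Let $P_1,P_2,\dots$ be independent sets, each containing every ridge independently with probability $\zeta^2$. Put $\Lambda_j=\Lambda+\operatorname{span}(P_1\cup\dots\cup P_j)$. Let $A_j$ be the set of ridges that, for $\Lambda_j$, are unfrozen and lie in at least $\zeta^{-2d}=\zeta n$ defective simplices. Then $\Lambda_j$ has at most $\zeta nN+n|A_j|$ defective simplices.

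Let $\tau\in A_j$. It is frozen for $\Lambda_{j+1}$ if $P_{j+1}$ contains the other $d$ ridges of some defective simplex through $\tau$. These sets of $d$ ridges are pairwise disjoint, so this has probability at least $1-1/e>1/2$. Each ridge becomes frozen at most once. Hence $\sum_j\mathbb E|A_j|\le2N$.

Take $P=P_1\cup\dots\cup P_j$, with $j$ uniform in $\{0,\dots,\lceil1/\zeta\rceil\}$. ∎

**Proof of Theorem A(1).** Generate $Y$ from independent uniform simplices $\sigma_1,\dots,\sigma_m$, where $m$ is Poisson with mean $-|T|\log(1-p)=O(N)$. Fix a field $\mathbb K$, and adjoin indeterminates $x_{i,\tau}$. Put $g_i=\sum_{\tau\subset\sigma_i}x_{i,\tau}\tau$. By expanding minors, the rank of $g_1,\dots,g_m$ equals the size $\nu$ of a largest matching of indices $i$ to ridges $\tau\subset\sigma_i$. This number does not depend on $\mathbb K$.

Append the vectors of an independent copy of $P$, and replace $\partial\sigma_i$ by $g_i$ for one index at a time. The $i$th replacement changes the rank by at most one, and only if $\sigma_i$ is defective for the span of all the other vectors. Since $\sigma_i$ is independent of those vectors, this has probability $O(\zeta)$. Therefore $\mathbb E|\operatorname{rank}_{\mathbb K}\partial-\nu|=O(\zeta N)$.

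It follows that $\mathbb Eb_\ell=O(\zeta N)$ uniformly in $\ell$. Use this bound for $\ell\le\zeta^{-1/2}$, and use (1) for larger primes. This gives
$$\mathbb E\,b(Y)=O(n^d/\log n).\tag{2}$$
Every difference of Betti numbers in the statement is at most $b(Y)$. ∎

**Proof of Theorem A(2).** Let $Y'=Y_d(n,(c_d-\varepsilon/2)/n)$. Obtain $Y$ by keeping each simplex of $Y'$ independently with probability at most $q$, where $q<1$ is a constant. Whp the following hold:

- $|Y'|=O(n^d)$ and $b(Y')=o(n^d)$;
- the conclusions of (Q1) and (Q2) hold for $Y'$;
- $Y'$ contains at most $\log n$ boundaries of $(d+1)$-simplices, and no two share a simplex.

The last item is a first-moment count. Condition on such a $Y'$.

An *$\ell$-circuit* is a minimal support of a nonzero $d$-cycle over $\mathbb F_\ell$. If $b_\ell(Y')=0$, the only $\ell$-circuits are the boundaries of $(d+1)$-simplices.

For each of the $O(n^d)$ other primes, the cycle space has dimension $h\le\log n+b(Y')=o(n^d)$. The line of cycles supported on a circuit is cut out by the vanishing of $h-1$ coordinates. So there are at most $\binom{|Y'|}{h-1}=e^{o(n^d)}$ circuits.

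Every circuit is a core. By (Q2), one that is not the boundary of a $(d+1)$-simplex survives in $Y$ with probability at most $q^{\delta n^d}$. By a union bound, whp none survives, for any prime.

Hence $\beta_d(Y;\mathbb F_\ell)=\beta_d(Y;\mathbb Q)$ for all $\ell$, and $\operatorname{Tor}Y=0$. The universal coefficient theorem gives the statement for all rings. ∎

## 4. The shadow is large in every link

In Sections 4 and 5, assume $np\to c>c_d$ and write $a=a(c)$. For a set $\rho$ of $d-1$ vertices, let $T_\rho$ be the set of the $\Theta(n^2)$ simplices containing it.

**Proposition 4.** Fix $\varepsilon>0$. Wop, for all $\rho$ and all primes $\ell$,
$$|\mathrm{Sh}_\ell(Y)\cap T_\rho|\ge(a^{d+1}-\varepsilon)|T_\rho|.\tag{3}$$

*Proof.* It suffices to treat one $\rho$, with $\varepsilon<a^{d+1}$. Choose $c_1\in(c_d,c)$ with $a(c_1)^{d+1}>a^{d+1}-\varepsilon/4$, and put $q=(c-c_1)/(4n)$. Let $Y_1=Y_d(n,c_1/n)$, let $S_1,S_2,S_3$ be independent copies of $Y_d(n,q)$, and put $Y_{i+1}=Y_i\cup S_i$.

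*Step 1: the integral shadow.* Condition on $Y_1$. For $\sigma\in\mathrm{Sh}_{\mathbb Q}(Y_1)$, the class of $\partial\sigma$ lies in $\operatorname{Tor}Y_1$. Call such a $\sigma$ *essential* if its class is not generated by the classes indexed by $(S_1\cap\mathrm{Sh}_{\mathbb Q}(Y_1))\setminus\{\sigma\}$.

By Lemma 2(b), at most $b(Y_1)$ essential simplices lie in $S_1$. Being essential is independent of lying in $S_1$. So the expected number of essential simplices is at most $\mathbb Eb(Y_1)/q=o(n^{d+1})$, by (2). Every other member of $\mathrm{Sh}_{\mathbb Q}(Y_1)$ lies in $\mathrm{Sh}_{\mathbb Z}(Y_2)$.

Put $B=\mathrm{Sh}_{\mathbb Z}(Y_2)\cap T_\rho$. By (Q1) and symmetry, $\mathbb E|B|\ge(a^{d+1}-\varepsilon/4)|T_\rho|$ for large $n$. Thus $|B|\ge(a^{d+1}-\varepsilon/2)|T_\rho|$ with probability at least $\varepsilon/4$. Condition on such a $Y_2$.

*Step 2: robustness under deletions.* Put $k=\lfloor\sqrt n\rfloor$ and $m=\varepsilon|T_\rho|/4$. Fix $D\subseteq T$ with $|D|\le k$. In $M(Y_2\setminus D)$, the classes of $\partial\sigma$ for $\sigma\in B\setminus D$ lie in the subgroup generated by the at most $k$ classes indexed by $D$.

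Let $R$ be $\mathbb Q$ or $\mathbb Z_{(\ell)}$, and let $i\in\{2,3\}$. Say that $(R,i)$ *fails* if, after tensoring with $R$, more than $m$ of these classes lie outside the span of those indexed by $S_i\cap(B\setminus D)$. By Lemma 2(a), there are at most $n^{2k}$ possible spans. A given span can occur only if $S_i$ avoids every index whose class lies outside it. So failure has probability at most
$$n^{2k}(1-q)^m=e^{-\Omega(n)}.$$

Apply this to $(\mathbb Q,2)$. Also apply it to $(\mathbb Z_{(\ell)},3)$ for each of the $O(n^d)$ primes dividing $|\operatorname{Tor}(Y_3\setminus D)|$; this list is independent of $S_3$. For all other primes, $\mathrm{Sh}_\ell(Y_3\setminus D)=\mathrm{Sh}_{\mathbb Q}(Y_3\setminus D)$. So if nothing fails, then for every $\ell$,
$$|\mathrm{Sh}_\ell(Y_4\setminus D)\cap T_\rho|\ge|B|-k-m\ge(a^{d+1}-\varepsilon)|T_\rho|.$$
There are $e^{o(n)}$ choices of $D$. Hence whp this holds for all of them.

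*Step 3: amplification.* We use a differential inequality of the type in [5]. Let $\mathcal D$ be the decreasing family of complexes that violate (3) for some $\ell$. Let $H(Y)$ be the least number of simplices whose deletion puts $Y$ in $\mathcal D$. Steps 1 and 2 give $\mathbb EH(Y_4)\ge\varepsilon k/5$.

Both $H(Y)$ and $|Y|-H(Y)$ are increasing, the latter being the size of a largest subset of $Y$ in $\mathcal D$. At density $s$, Harris's inequality therefore gives
$$s(1-s)\frac{d}{ds}\mathbb P_s(\mathcal D)=\operatorname{Cov}_s(|Y|,1_{\mathcal D})\le\operatorname{Cov}_s(H,1_{\mathcal D})=-\mathbb E_sH\cdot\mathbb P_s(\mathcal D).$$
The density $p'$ of $Y_4$ satisfies $p'/p\le1-\Omega(1)$. Integrating from $p'$ to $p$ gives
$$\mathbb P_p(\mathcal D)\le(p'/p)^{\varepsilon k/5}=e^{-\Omega(\sqrt n)}.\qquad∎$$

## 5. The unique-neighbour argument

### A matching local upper bound

Two ridges are adjacent if they lie in a common simplex of $Y$. Fix $r$. The *ball* of a ridge $\tau$ consists of the simplices of $Y$ that contain a ridge within distance $r$ of $\tau$.

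Call $\tau$ *$r$-free* if some integer cocycle $f$, supported within distance $r$ of $\tau$, has $f(\tau)=1$. We call $f$ a *witness*. This property depends only on the ball.

**Exploration.** Let $A$ be a set of at most $\sqrt n$ vertices, and let $\mathcal R$ be a bounded set of ridges inside $A$. Condition on the status of some simplices, each with at most one vertex outside $A$. Assume that:

- those found present lie inside $A$ and contain no ridge of $\mathcal R$;
- no simplex $\tau\cup w$ with $\tau\in\mathcal R$ and $w\notin A$ has been examined.

Explore the balls of $\mathcal R$ breadth first. At each ridge $\tau$ reached, the $(1-o(1))n$ simplices $\tau\cup w$ with $w$ outside $A$ and not yet seen are unexamined. Whp none of the $O(\sqrt n)$ other simplices through $\tau$ is present, apart from the one by which $\tau$ was reached.

So, up to $o(1)$ in total variation, the balls are disjoint independent trees. Each ridge has $\mathrm{Poisson}(c)$ child simplices, and each simplex brings a new vertex and $d$ child ridges.

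In such a tree, the root is $r$-free exactly when every child simplex has a child ridge that is $(r-1)$-free in its subtree. For sufficiency, add the witnesses with suitable signs. For necessity, follow nonzero values of the cocycle down the tree. The root is therefore $r$-free with probability $t_r$, where
$$t_{-1}=0,\qquad t_r=e^{-c(1-t_{r-1})^d},\qquad t_r\uparrow t.$$

For $W\subseteq E$, $Q\subseteq[n]$ and $\tau\in E$, define
$$V_W(Q)=\Bigl\{v\notin Q:\ \rho\cup v\in W\text{ for all }\rho\in\tbinom Q{d-1}\Bigr\},\qquad N_\ell(\tau)=\{v:\tau\cup v\in\mathrm{Sh}_\ell(Y)\}.$$

**Lemma 5.** Fix $\varepsilon>0$, take $r$ large, and let $W$ be the set of ridges that are not $r$-free. Wop:

(a) $\bigl||V_W(Q)|/n-a^{\binom{|Q|}{d-1}}\bigr|\le\varepsilon$ whenever $d-1\le|Q|\le2d+1$.

(b) For all $\tau$ and $\ell$, at most $\varepsilon n$ vertices $v\in N_\ell(\tau)$ are such that $\tau\cup v$ has a ridge outside $W$.

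*Proof.* Fix $Q$. Sample $m=\lceil n^{1/4}\rceil$ independent uniform vertices $v_i\notin Q$. At step $i$, expose the balls of the ridges $\rho\cup v_i$ for $\rho\in\binom Q{d-1}$. Wop all ridge degrees are at most $n^{1/(10r+10)}$, and then $o(\sqrt n)$ vertices are ever seen.

While fewer than $\sqrt n-1$ vertices have been seen, $v_i$ is new with conditional probability $1-o(1)$, and the exploration above applies. So the conditional probability that $v_i\in V_W(Q)$ is $(1-t_r)^{\binom{|Q|}{d-1}}+o(1)$. By Azuma's inequality, the sample frequency is wop within $\varepsilon/4$ of this value. By Hoeffding's inequality conditional on $Y$, it is also wop within $\varepsilon/4$ of $|V_W(Q)|/n$. A union bound over $Q$ proves (a).

Apply the same sampling argument with $Q=\tau$. Wop, for all but $\varepsilon n$ vertices $v$, no two ridges of $\sigma=\tau\cup v$ are within distance $r$. If such a $\sigma$ has an $r$-free ridge, its witness satisfies $f(\partial\sigma)=\pm1$. Then $\sigma\notin\mathrm{Sh}_{\mathbb Q}(Y)$. This proves (b). ∎

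### Eliminating most ridges

**Proposition 6.** Fix $\eta>0$. There is $\gamma\in(0,1/4)$ such that, wop, for every prime $\ell$ the set
$$F=F_\ell(Y)=\{\tau:|N_\ell(\tau)|\ge(a^d-\gamma)n\}$$
has the following properties.

(a) $|V_F(\tau)|\ge(a^d-\eta)n$ for every ridge $\tau$.

(b) The map $\partial:\mathbb Z^F\to\mathcal Z$ is onto, and every cycle in $\mathbb Z^F$ is zero in $M(Y)\otimes\mathbb Z_{(\ell)}$.

We call a complex with these properties *good*. Note that $F_\ell(Y)$ increases with $Y$.

*Proof.* Take $\varepsilon$ small in terms of $d$ and $\eta$, and put $\gamma=\sqrt\varepsilon$. Assume the conclusions of Lemma 5, and those of Proposition 4 with $\varepsilon/2$.

*Local smallness.* Lemma 5 gives $|N_\ell(\tau)|\le\varepsilon n$ for $\tau\notin W$, and $|N_\ell(\tau)|\le(a^d+2\varepsilon)n$ for every $\tau$.

Fix $\rho$, and suppose that $xn$ ridges containing $\rho$ lie in $W\setminus F$. Each simplex of $T_\rho$ has two ridges containing $\rho$. Hence
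$$a^{d+1}-\varepsilon\le n^{-2}\sum_{\tau\supset\rho}|N_\ell(\tau)|\le(a+\varepsilon)(a^d+2\varepsilon)-x\gamma+\varepsilon .$$
So $x\le7\sqrt\varepsilon$. Together with Lemma 5(a), this proves (a). It also shows that $V_F(Q)\ne\emptyset$ whenever $d-1\le|Q|\le2d+1$. Moreover, Lemma 5 and the definition of $F$ give
$$|V_W(\tau)\setminus N_\ell(\tau)|\le(\gamma+2\varepsilon)n\qquad(\tau\in F).\tag{4}$$

*Unique neighbours.* Suppose that all ridges of $\sigma$ lie in $F$. We have $V_W(\sigma)\subseteq V_W(\tau)$ for each ridge $\tau\subset\sigma$, and $|V_W(\sigma)|>(d+1)(\gamma+2\varepsilon)n$. By (4), some $v\in V_W(\sigma)$ lies in $N_\ell(\tau)$ for every $\tau\subset\sigma$. So all simplices of $\sigma\cup v$ other than $\sigma$ lie in $\mathrm{Sh}_\ell(Y)$. By (UN), so does $\sigma$. Thus
$$\text{every simplex whose ridges all lie in }F\text{ belongs to }\mathrm{Sh}_\ell(Y).\tag{5}$$

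*Coning.* Write $v*z$ for the cone with apex $v$ over a chain $z$, with degenerate faces set to zero. Then $\partial(v*z)=z-v*\partial z$. For each $(d-1)$-set $\rho$, choose $v_\rho\in V_F(\rho\cup\{1\})$ and put
$$h(\rho)=v_\rho*(\rho-1*\partial\rho)\in\mathbb Z^F .$$
Extend $h$ linearly. Then $\partial h(z)=z$ for $z\in\mathcal Z$, which proves surjectivity.

For $\tau\in F$, the cycle $y=\tau-h(\partial\tau)\in\mathbb Z^F$ uses only vertices in
$$Q=\tau\cup\{1\}\cup\{v_\rho:\rho\subset\tau\}.$$
Since $|Q|\le2d+1$, we can choose $w\in V_F(Q)$. Then $y=\partial(w*y)$, and every simplex of $w*y$ has all its ridges in $F$. By (5), $\tau=h(\partial\tau)$ in $M(Y)\otimes\mathbb Z_{(\ell)}$. Hence every cycle $z\in\mathbb Z^F$ equals $h(\partial z)=0$ there. ∎

## 6. The residual graph

We now prove Theorem B. If $np\ge2d\log n$, then $\mu\to0$ and (Q3) applies. Passing to subsequences leaves two regimes.

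- **Regime I:** $np\to c\in(c_d,\infty)$. Put $Y_0=Y$ and $c_0=c$, and take $\eta>0$ small.
- **Regime II:** $np\to\infty$ and $np\le2d\log n$. Choose constants $c_0>c_d$ and $\eta>0$ with $a(c_0)^d-2\eta\ge1-\frac1{20d}$. Couple $Y_0=Y_d(n,c_0/n)\subseteq Y$, independently over simplices.

Put
$$\theta=\exp\bigl(-np(a(c_0)^d-2\eta)\bigr),\qquad\alpha=d\,np\,\theta .$$
In Regime I, $\theta\to te^{2c\eta}$. So Lemma 1 gives $\alpha\le\alpha_0<1$ for large $n$, with one constant $\alpha_0$ for all small $\eta$. In Regime II, $\alpha\to0$.

Apply Proposition 6 to $Y_0$. Starting from $E\setminus F_\ell(Y_0)$, repeatedly remove a ridge that is the only remaining ridge of some simplex of $Y$. Call the result $U_\ell$. It is the largest subset of $E\setminus F_\ell(Y_0)$ that no simplex of $Y$ meets in exactly one ridge.

Let $\Gamma_\ell$ be the bipartite incidence graph between $U_\ell$ and the simplices of $Y$ having a ridge in $U_\ell$. Its edges carry the signs of the boundary matrix. Every simplex has degree at least two in $\Gamma_\ell$.

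Suppose that $Y_0$ is good. By Proposition 6(b), the span of $F_\ell(Y_0)$ in $M(Y)\otimes\mathbb Z_{(\ell)}$ maps isomorphically onto $\mathcal Z\otimes\mathbb Z_{(\ell)}$. It is therefore a complement of the homology. Every removed ridge lies in this span. Taking the quotient gives
$$H_{d-1}(Y;\mathbb Z)\otimes\mathbb Z_{(\ell)}\cong\bigoplus_{\Gamma'}\operatorname{coker}(\Gamma')\otimes\mathbb Z_{(\ell)}.\tag{6}$$
Here $\Gamma'$ runs over the components of $\Gamma_\ell$. The group $\operatorname{coker}(\Gamma')$ has the ridges of $\Gamma'$ as generators, with one signed relation for each of its simplices.

**Lemma 7.** If a cocycle of $Y$ with values in $\mathbb Q$ or $\mathbb F_\ell$ has fewer than $n/4$ ridges in its support, then its support lies in $U_\ell$.

*Proof.* The cocycle vanishes on $\partial\sigma$ for $\sigma\in\mathrm{Sh}_\ell(Y_0)$. Suppose it is nonzero on some $\tau\in F_\ell(Y_0)$. Each of the at least $n/4$ shadow simplices through $\tau$ then contains a further ridge of the support, and these ridges are distinct. This is impossible. So the support avoids $F_\ell(Y_0)$, and no simplex of $Y$ meets it exactly once. ∎

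**Lemma 8.** Let $Q$ be a set of at most $\log^2n$ vertices, and let $S$ be a set of ridges inside $Q$. Let $\mathcal E$ be an event determined by the simplices having at least $d$ vertices in $Q$, excluding the simplices $\tau\cup v$ with $\tau\in S$ and $v\notin Q$. Then, uniformly,
$$\mathbb P(\mathcal E,\ S\subseteq U_\ell)\le(1+o(1))\,\mathbb P(\mathcal E)\,\theta^{|S|}\quad\text{for each }\ell,$$
$$\mathbb P(\mathcal E,\ S\subseteq U_\ell\text{ for some }\ell)\le O(n^d)\,\mathbb P(\mathcal E)\,\theta^{|S|}.$$

*Proof.* Delete from $Y_0$ all simplices with at least $d$ vertices in $Q$, obtaining $Y^-$. This complex is distributed as $Y_0$ conditioned on an event of probability at least $\exp(-(\log n)^{O(1)})$. So $Y^-$ is good wop, and the exceptional probability is $o(\theta^{|S|})$. Also $Y^-$ is independent of $\mathcal E$.

Condition on a good $Y^-$, and put $F=F_\ell(Y^-)\subseteq F_\ell(Y_0)$. If $\tau\in U_\ell$, then $\tau\cup v\notin Y$ for all $v\in V_F(\tau)\setminus Q$. As $\tau$ ranges over $S$, this excludes at least $|S|(a(c_0)^d-2\eta)n$ distinct simplices. They are independent of $Y^-$ and $\mathcal E$, which gives the first bound.

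By (1), there are only $O(n^d)$ distinct sets $F_\ell(Y^-)$. This gives the second bound. ∎

**Lemma 9.** Put $m_0=d(2d+1)$. There is $L=O(\log n)$ such that whp, for all $\ell$, every path in $\Gamma_\ell$ has at most $L$ ridges, and every component has cycle rank less than $m_0$.

*Proof.* There are at most $N(dn)^L$ possible paths with $L+1$ ridges and $L$ simplices. By Lemma 8, one of them occurs in some $\Gamma_\ell$ with probability $O(n^{2d}\alpha^L)$. This is $o(1)$ for a suitable $L$.

Suppose there is no such path, but some component has cycle rank at least $m_0$. Choose a connected subgraph of cycle rank exactly $m_0$ and minimum degree at least two. A spanning tree of it has at most $2m_0$ leaves, and hence $O(\log n)$ nodes. Root this tree at a ridge. If it has $j$ simplices and $i$ non-root ridges, then $j\le i+2m_0$.

List the simplices with ancestors first. Each is its parent ridge together with one vertex. Call the simplex *old* if that vertex has appeared before. If $x$ simplices are old, then the $j$ simplices together have at least $1+d(j-x)$ ridges. Their full incidence graph therefore has cycle rank at most $dx$. Hence $x\ge2d+1$.

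We count such trees. There are $(\log n)^{O(1)}$ choices for the shape, for $2d+1$ old simplices, and for the added vertices of those simplices among the earlier vertices. The root has $N$ choices, each other simplex has at most $n$, and each other ridge has at most $d$. By Lemma 8, the total probability is at most
$$(\log n)^{O(1)}\max_{i,j}\ n^{2d}\,n^{j-2d-1}d^ip^j\theta^i\le(\log n)^{O(1)}n^{-1}(np)^{2m_0}=o(1).\qquad∎$$

**Proof of Theorem B(1).** A graph of cycle rank at most $m_0$ has at most $2^{m_0}$ perfect matchings, because any two differ by an element of its cycle space. So every minor of the matrix of a component has absolute value at most $2^{m_0}$. The order of the torsion of its cokernel divides every nonzero minor of maximal size. Now apply (6). ∎

From now on we need only the boundedly many primes $\ell\le2^{m_0}$. All counts of paths and cycles below are restricted to those with at most $L$ ridges, which whp omits nothing.

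## 7. Möbius bands

### Unbalanced cycles

Consider a cycle $C=\tau_1\sigma_1\cdots\tau_k\sigma_k$ in the ridge–simplex incidence graph. We call $k$ its *length*. It is *balanced* if the product of its $2k$ signs is $(-1)^k$, or equivalently if their sum is divisible by 4. The $k\times k$ matrix formed by the edges of $C$ is singular if $C$ is balanced, and has determinant $\pm2$ otherwise.

If all $\tau_i$ contain a common $(d-1)$-set, the coboundary of that set gives a kernel vector. If all $\sigma_i$ lie in one $(d+2)$-set, the boundary of that set gives a kernel vector on the other side. So the ridges of an unbalanced cycle have at most $d-2$ common vertices, and the cycle uses at least $d+3$ vertices.

Encode an unbalanced cycle as follows. Write $\tau_1$ in increasing order in $d$ slots. Each step around the cycle overwrites one slot. Record the slots overwritten, the $k$ vertices inserted, and the contents of the at most $d-2$ slots that are never overwritten. The final contents are again $\tau_1$, so this record determines the cycle and lists all its vertices. Consequently:

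- an unbalanced cycle has at most $k+d-2$ vertices, and so $k\ge5$;
- there are at most $d^kn^{k+d-2}$ unbalanced cycles of length $k$;
- only $O(k^2d^kn^{k+d-3})$ of them have fewer than $k+d-2$ vertices.

Lemma 8 now gives
$$\mathbb E\,\#\{\text{unbalanced cycles in }\Gamma_\ell\text{ of length}\ge K\}=O(n^{d-2}\alpha^K).\tag{7}$$

A *return* of $C$ is a path $\sigma'_1\tau'_1\cdots\tau'_{j-1}\sigma'_j$ in $\Gamma_\ell$, with $j\ge1$ and disjoint from $C$, such that:

- $\sigma'_1$ shares a ridge with a simplex of $C$;
- every vertex of $\sigma'_j$ occurs in $C$ or in an earlier $\sigma'_i$.

An unbalanced cycle in $\Gamma_\ell$ is *regular* if it has $k+d-2$ vertices and no return. Otherwise it is *irregular*.

A given cycle has $O(k(k+j)(dn)^{j-1})$ possible returns with $j$ simplices. By Lemma 8, the cycle and the return both occur with probability at most $2p^{k+j}\theta^{k+j-1}$. Let $I$ be the total number of irregular cycles over the primes $\ell\le2^{m_0}$. Summing over $k\ge5$ and $j\ge1$ gives
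$$\mathbb EI=O(n^{d-3}\,np\,\alpha^5)=o(\mu).\tag{8}$$
For the last equality, in Regime I we have $\mu=\Theta(n^{d-2})$. In Regime II we have $n^{d-2}\alpha^5=O(\mu e^{np/(4d)})=O(\mu\sqrt n)$.

### The components that carry torsion

A *$k$-band* is the join of a set of $d-2$ vertices with a triangulated Möbius strip that has $k$ triangles, each with exactly one boundary edge. Such a strip has $k$ vertices, all on its boundary. The smallest has the triangles $\{i,i+1,i+2\}$ modulo 5.

A band has $k$ *inner* ridges, each in two of its simplices, and $(d-1)k$ *side* ridges, each in one. Its simplices and inner ridges form a chordless unbalanced cycle. A band contained in $Y$ is *$\ell$-active* if all its inner ridges lie in $U_\ell$ and none of its side ridges does.

**Lemma 10.** (a) If $C$ is regular, every cycle in its component uses only nodes of $C$. If $C$ is also chordless, then it is a band and is the only cycle in its component.

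(b) Let $\Gamma'$ be a component of $\Gamma_\ell$ with no irregular cycle. The torsion of $\operatorname{coker}(\Gamma')$ is $\mathbb Z/2$ if $\Gamma'$ contains an $\ell$-active band, and is trivial otherwise.

*Proof.* (a) Since $C$ has $k+d-2$ vertices, its ridges share a set $\kappa$ of exactly $d-2$ vertices. Glue abstract copies of the triangles $\sigma_i\setminus\kappa$ cyclically along the edges $\tau_i\setminus\kappa$. The result is a surface with one vertex for each insertion in the encoding, so its Euler characteristic is $k-2k+k=0$. It is non-orientable, since $C$ is unbalanced. Thus it is a Möbius strip.

Its $k$ vertices are distinct in $[n]$, so its boundary edges are distinct. Hence a ridge outside $C$ lies in at most one simplex of $C$. If $C$ is chordless, then the strip is embedded and $C$ is a band.

Suppose that a cycle $C'$ in the component has a node outside $C$. If $C'$ meets $C$, take an arc of $C'$ with its ends on $C$ and its nonempty interior outside $C$. By the previous paragraph, this interior contains a simplex. If $C'$ misses $C$, take a shortest path from $C$ to $C'$ and continue around $C'$, stopping just before it closes.

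In either case, keep the part from the first to the last simplex outside $C$. The last simplex has two distinct ridges that lie in earlier simplices or in simplices of $C$. These two ridges cover its vertices. We have found a return, a contradiction.

(b) Suppose first that $\Gamma'$ has a chordless unbalanced cycle $C$. By (a), it is a band and the only cycle. Repeatedly delete a ridge of degree one together with its simplex, and delete isolated ridges. These operations preserve the torsion and the degrees of the remaining simplices. The final graph has minimum degree at least two, so it is either $C$ or empty.

A side ridge of $C$ in $U_\ell$ cannot be deleted while its simplex in $C$ remains. If there is no such side ridge, no node of $C$ is ever deleted. So the final graph is $C$ exactly when the band is active, and then the torsion is $\mathbb Z/2$.

Now suppose that $\Gamma'$ has no chordless unbalanced cycle. We show that its matrix is totally unimodular, so that the cokernel is free. Otherwise (Q4) gives an induced subgraph with even degrees whose signs do not sum to a multiple of 4. Its edges split into cycles, and one of them, $C$, is unbalanced.

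By (a), all these cycles use only nodes of $C$, so all their ridges contain $\kappa$. A simplex has at most three ridges containing $\kappa$. Every simplex therefore has degree 0 or 2 in this induced subgraph. So $C$ is chordless, a contradiction. ∎

Let $X'$ be the number of 2-active bands. By Lemma 10(a), an active band whose component contains an irregular cycle is itself irregular. Hence (6) and Lemmas 9 and 10 give, whp,
$$|X-X'|+\log|G|=O(I).\tag{9}$$
By (8), it remains to estimate $X'$.

### Counting bands

**Lemma 11.** For fixed $k\ge5$, the number of $k$-bands on $[n]$ is
$$(1+o(1))\frac{n^{k+d-2}}{(d-2)!}\cdot\frac{w_k}{4k},\qquad w_k=2^k-2k(k-2).$$

*Proof.* There are $(1+o(1))n^{k+d-2}/(2k(d-2)!)$ choices for the $d-2$ joined vertices and the boundary cycle. Identify that cycle with $\mathbb Z/k$.

Choose an oriented inner edge $(i,i+g)$, where $2\le g\le k-2$. Cross the triangles in order. Both ends of the current inner edge move the same way around the boundary, and we choose the direction of crossing so that they move forward. Each step advances one end by 1, and after $k$ steps the ends are exchanged. So the gap performs a $\pm1$ walk of length $k$ from $g$ to $k-g$ inside $\{2,\dots,k-2\}$.

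Conversely, any $i$ and any such walk define a strip. Each boundary edge is used once, and the inner edges are distinct because their endpoint sums are distinct modulo $k$.

By the reflection principle, the number of walks starting at $g$ is
$$\binom kg-2k+1_{g=2}+1_{g=k-2}.$$
These numbers sum to $w_k$. There are $k$ choices of $i$, and each strip has $2k$ oriented inner edges. So there are $w_k/2$ strips with the given boundary. ∎

We now compare $X'$ with a count $Z$ that is determined locally.

**Regime I.** Fix $K$ and $r$. Let $Z$ count the bands $B\subseteq Y$ of length at most $K$ such that, in $Y\setminus B$, all inner ridges are $r$-free and no side ridge is. The exploration and Lemma 11 give
$$\mathbb EZ\sim\frac{n^{d-2}}{(d-2)!}\sum_{k=5}^K\frac{w_k}{4k}\bigl(c\,t_r(1-t_r)^{d-1}\bigr)^k.\tag{10}$$

Condition on $B\subseteq Y$. The law of $Y'=Y\setminus B$ is within $o(1)$ of the unconditioned law of $Y$. Whp the ridges of $B$ have disjoint balls of size $o(n)$ in $Y'$.

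A given ridge of $B$ lies in $U_2(Y')$ with probability at most $\theta+o(1)$, by Lemma 8. It is $r$-free in $Y'$ with probability $t_r+o(1)$, and whp it then lies in $U_2(Y')$, by Lemma 7. So, outside an event of probability at most $dK(\theta-t_r)+o(1)$, every ridge of $B$ that is not $r$-free lies outside $U_2(Y')\supseteq U_2(Y)$.

We claim that, outside these exceptional events, $B$ is 2-active exactly when it is counted by $Z$. If some inner ridge is not $r$-free, neither holds.

Otherwise, take witnesses $f_\tau$ in $Y'$ for the $r$-free ridges of $B$. Each vanishes on the other ridges of $B$. The sum of the inner witnesses is a cocycle of $Y$ modulo 2. By Lemma 7, all inner ridges lie in $U_2(Y)$.

If a side ridge $\tau$ is $r$-free, we can add a rational combination of the inner witnesses to $f_\tau$ to obtain a cocycle of $Y$. This is possible because the inner matrix has determinant $\pm2$. So $\tau\in U_2(Y)$ by Lemma 7. Thus a side ridge lies in $U_2(Y)$ exactly when it is $r$-free, which proves the claim.

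Together with (7), the claim gives
$$\limsup_{n\to\infty}\ n^{2-d}\,\mathbb E|X'-Z|\le O(\alpha_0^K)+O_K(te^{2c\eta}-t_r).\tag{11}$$

**Regime II.** Call a band $B\subseteq Y$ *bare* if its inner ridges lie in no other simplex of $Y$. Let $Z$ count the bare 5-bands. By Lemmas 1 and 11,
$$\mathbb EZ\sim\frac{n^{d-2}(np)^5e^{-5np}}{10\,(d-2)!}\sim\mu .$$
There are three sources of difference between $X'$ and $Z$.

- Active bands of length at least 6 have expected number $O(n^{d-2}\alpha^6)$, by (7).
- An active 5-band that is not bare has a further simplex through an inner ridge. That simplex has a second ridge in $U_2$. This ridge is not inner, since two inner ridges that span a simplex span one of the band's own. By Lemma 8, the expected number of such bands is $O(n^{d-2}\alpha^6)$.
- The inner ridges of a bare band support a cocycle modulo 2, so they lie in $U_2$. If the band is not active, some side ridge lies in $U_2$. Apply Lemma 8 with $S$ consisting of that ridge and $\mathcal E$ the event that the band is bare. The expected number of such bands is $O(\theta\mu)$.

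By the choice of $\theta$, we have $n^{d-2}\alpha^6=O(\mu\,np\,e^{-np/2})$. Hence
$$\mathbb E|X'-Z|=o(\mu).\tag{12}$$

### Moments and conclusion

In both regimes we claim that, for each fixed $m$,
$$\mathbb E\,[Z(Z-1)\cdots(Z-m+1)]=(\mathbb EZ)^m+o(1+\mu^m).\tag{13}$$
Tuples of vertex-disjoint bands contribute $(1+o(1))(\mathbb EZ)^m$. This follows from the exploration in Regime I and from independence in Regime II.

Split any other tuple of distinct bands into clusters, joining two bands when they share a ridge. A single band has $d-2$ more vertices than simplices. Build a larger cluster from one band by adding simplices one at a time, each sharing a ridge with an earlier one. Each addition brings at most one vertex. The last brings none, because it shares two ridges with its neighbours in its band.

So if the tuple has $h$ clusters, $v$ vertices and $s$ simplices, and is not vertex-disjoint, then $v-s\le h(d-2)-1$. It also has at least $5h$ distinct inner ridges. There are boundedly many isomorphism types of tuples, and each contributes
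$$O\bigl(n^{v-s}(np)^se^{-5h\,np}\bigr)=O\bigl(\mu^h(\log n)^{O(1)}/n\bigr).$$
In Regime I the exponential factor is of constant order, and in Regime II it comes from bareness. This proves (13).

If $\mathbb EZ$ has a finite limit, (13) shows that $Z$ is asymptotically Poisson with that mean. If $\mathbb EZ\to\infty$, then (13) with $m=2$ gives $Z/\mathbb EZ\to1$ in probability.

In Regime II, parts (2) and (3) of Theorem B now follow from (8), (9) and (12).

In Regime I, choose $K$ large, and then $\eta$ small and $r$ large. By (10) and (11), the upper limits of $|\mathbb EZ-\mu|/\mu$ and $\mathbb E|X'-Z|/\mu$ can be made arbitrarily small. The variables $X$ and $G$ do not depend on these parameters. So (8) and (9) give parts (2) and (3) here as well. This completes the proof of Theorem B. ∎
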